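\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\up}{{\uparrow}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title[Subspace designs in bounded dimension]{Subspace designs exist beyond a dimension that does not depend on the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for all $t<k$ there is a number $n_0$, depending on $k$ alone, such that a simple $t$-$(n,k,\lambda)_q$ design exists whenever $n\ge n_0$ and the trivial necessary conditions hold. In the existence theorem of Keevash, Sah, and Sawhney the threshold also depends on $q$ and $\lambda$. In particular, for every strength there is one dimension in which $q$-Steiner systems exist over all finite fields.

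The designs are assembled from lifted rank-metric codes and corrected by local exchanges. No nibble is used.

\medskip\noindent
\textbf{Keywords:} Subspace designs, $q$-Steiner systems, constant dimension codes, rank-metric codes.\\
\textbf{MSC:} 05B05; 51E10, 51E20, 94B25
\end{abstract}
\maketitle

\section{Introduction}
Designs over finite fields have been studied since the 1970s, and network coding \cite{KK} has renewed the interest in them. A \emph{$t$-$(n,k,\lambda)_q$ design} is a multiset of $k$-subspaces of $\F_q^n$ that covers every $t$-subspace exactly $\lambda$ times. It is \emph{simple} if no member is repeated. For $\lambda=1$ it is a \emph{$q$-Steiner system} $S_q(t,k,n)$, and then it is a constant dimension code of the maximum size $A_q(n,2(k-t+1);k)$. Double counting shows that the index $\lambda$ has to be \emph{admissible}, i.e.,
\[
\gauss{k-i}{t-i}\ \text{ divides }\ \lambda\gauss{n-i}{t-i}\qquad\text{for }0\le i\le t .
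\]

By \cite{KSS}, this is sufficient once $n$ is large in terms of $k$, $q$, and $\lambda$. That theorem does not cover the usual situation of finite geometry, in which the dimension is fixed and the field varies. There, the number of $t$-subspaces in one $k$-subspace is about a fixed power of the number of all $t$-subspaces, and the random greedy covering used in \cite{KSS} is not available. We remove the dependence on both $q$ and $\lambda$.

\begin{theorem}\label{thm:main}
For all $1\le t<k$ there is an integer $n_0=n_0(k)$ with the following property. For every prime power $q$, every $n\ge n_0$, and every admissible $\lambda$ with $1\le\lambda\le\gauss{n-t}{k-t}$, there is a simple $t$-$(n,k,\lambda)_q$ design.
\end{theorem}

\begin{theorem}\label{thm:steiner}
Let $1\le t<k$, let $n$ be sufficiently large in terms of $k$ and $c$, and let $q$ be any prime power for which $\lambda=1$ is admissible. Then every set of $k$-subspaces of $\F_q^c\le\F_q^n$ that pairwise meet in dimension less than $t$ is contained in an $S_q(t,k,n)$. In particular,
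\[A_q(n,2(k-t+1);k)=\gauss{n}{t}\Big/\gauss{k}{t}.\]
\end{theorem}

For example, for every large $n\equiv2,4\pmod 6$, a Steiner quadruple system $S_q(3,4,n)$ exists for all $q$ at once.

Section~\ref{sec:previous} reviews earlier results and names the ideas that we borrow. Section~\ref{sec:prelim} introduces the sets of $t$-subspaces on which our induction runs. We decompose them with signs in Section~\ref{sec:signed} and turn signed decompositions into absorbers in Section~\ref{sec:absorber}. Section~\ref{sec:lifts} decomposes their lifts exactly. The induction in Section~\ref{sec:smallest} gives designs of the smallest admissible index, and Section~\ref{sec:other} treats all other indices. Open problems are collected in Section~\ref{sec:conclusions}, and an arithmetic lemma is proved in the appendix.

\section{Previous work}\label{sec:previous}
For $t=\lambda=1$ the designs are the classical spreads. Thomas \cite{Thomas} found the first nontrivial simple $2$-designs, and Suzuki \cite{Suzuki} extended them to all $q$. Ray-Chaudhuri and Singhi \cite{RCS} proved that, for given $t,k,n,q$, a design with repetitions allowed exists for every sufficiently large admissible index. Fazeli, Lovett, and Vardy \cite{FLV} obtained nontrivial simple designs of every strength, with an index that grows with $n$.

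The first nontrivial $q$-Steiner system with $t\ge2$ was an $S_2(2,3,13)$, found by computer \cite{BEOVW}. The closest result to ours is that of Keevash, Sah, and Sawhney \cite{KSS}, who proved the existence of simple designs for admissible parameters with $n\ge n_0(q,k,\lambda)$. The recent preprint \cite{STS} is devoted to Steiner systems with $(t,k)=(2,3)$. We do not use it, and we claim nothing new for that case.

Several ingredients of our proof have been used before. The rank-metric codes are those of Delsarte and Gabidulin \cite{Delsarte,Gabidulin}, lifted as in \cite{SKK}. Passing from a design of large index to an inflated design of index one goes back to Wilson \cite{Wilson} and Blanchard \cite{Blanchard}. Local decoders, the splitting and elimination steps of Lemma~\ref{lem:absorber}, and the generating set in Section~\ref{sec:other} follow Keevash \cite{Keevash}. Their versions for subspaces, and the use of blocks with small span over an extension field as a template, are due to \cite{KSS}. The masking in Lemma~\ref{lem:labels} is a standard device of secure computation, see \cite{IK}.

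\section{Preliminaries}\label{sec:prelim}
We call $t$-subspaces \emph{edges} and $k$-subspaces \emph{blocks}. A \emph{graph} is a set of edges, identified with its characteristic vector, and $\Gamma(A)$ is the graph of all edges in a space $A$. A multiset $\cQ$ of blocks \emph{decomposes} $\partial\cQ=\sum_{B\in\cQ}\Gamma(B)$. It is a \emph{packing} if $\partial\cQ$ is a graph. For a graph $G$, let $\Lambda(G)$ be the group generated by all $\Gamma(B)\subseteq G$, where $B$ is a block.

A quantity is \emph{bounded}, written $O(1)$, if it is at most a function of $k$ and of the quantities that have already been assumed bounded. Such bounds never depend on $q$, $n$, or $\lambda$. Dimensions, tensor products, and $\Hom$ refer to $\F_q$ unless a field is indicated. For a vector space $N$ over $F\supseteq\F_q$ we identify $\Hom(A,N)$ with $\Hom_F(A\otimes F,N)$.

The admissible indices are the multiples of a number $\lambda_0=\lambda_0(q,n)\le q^{O(1)}$. Put $h=(2k)!$ and $L=\F_{q^h}$.

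\begin{lemma}\label{lem:rcs}
If $\dim A\ge2k$ and $\dim A\equiv n\pmod h$, then $\lambda_0\Gamma(A)\in\Lambda(\Gamma(A))$.
\end{lemma}
\begin{proof}
By Appendix~\ref{app:period}, $\lambda_0$ is admissible in dimension $\dim A$. By \cite{RCS} there are designs on $A$ whose indices differ by $\lambda_0$. Subtract them.
\end{proof}

\begin{lemma}\label{lem:decoder}
There is a positive integer $\Delta\le q^{O(1)}$ such that, for every edge $Z$ in a $(t+k)$-space $A$, the vector $\Delta Z$ is an integer combination of the $\Gamma(B)$, $B\le A$, with coefficients of absolute value at most $q^{O(1)}$.
\end{lemma}
\begin{proof}
The incidence matrix of edges and blocks of $A$ is square and nonsingular \cite{Kantor}. So the rational combination giving $Z$ is unique, and it is constant on the $t+1$ orbits of the stabilizer of $Z$. Apply Cramer's rule to the reduced system of size $t+1$.
\end{proof}

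\subsection{Lifts and exchanges}
If $A\cap N=0$ and $f\in\Hom(A,N)$, then $A^f=\{a+f(a):a\in A\}$ is a \emph{lift} of $A$. For a graph $G$ we put $G^f=\{Z^f:Z\in G\}$, and $G\up N$ is the graph of all lifts of edges of $G$ by maps into $N$.

\begin{lemma}\label{lem:code}
Let $F\supseteq\F_q$ be a finite field, $\dim A\ge t\ge j\ge0$, and let $y\colon A\otimes F\to F^j$ be $F$-linear and onto. Let $\dim_FN\ge\dim A$ and $C_0=\{\sigma y:\sigma\in\Hom_F(F^j,N)\}$. Then there are a subspace $C$ with $C_0\le C\le\Hom(A,N)$ and a map $f_0$ such that
\begin{enumerate}
\item[(a)] restriction $C\to\Hom(Z,N)$ is bijective for every edge $Z$ with $y(Z\otimes F)=F^j$;
\item[(b)] $\dim_F(\ker f\cap\ker y)\le t-j$ for all $f\in(C\setminus C_0)\cup(C+f_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $N$ as an extension field of $F$ and embed $\ker y$ in it. Let $C$ consist of the maps given on $\ker y$ by a linearized polynomial of $|F|$-degree less than $t-j$. Let $f_0$ be given there by one of $|F|$-degree $t-j$. Counting roots gives (b), and interpolation on the $(t-j)$-space $\ker y\cap(Z\otimes F)$ gives (a).
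\end{proof}

For $F=\F_q$ and $j=0$ this is the Gabidulin code, and $f_0$ may have any prescribed edge as its kernel. For a block $B$ every coset of $C$ decomposes $\Gamma(B)\up N$. This gives the \emph{exchange}
\begin{equation}\label{eq:exchange}
\Gamma(B)=\sum_{f\in C+f_0}\Gamma(B^f)-\sum_{f\in C\setminus0}\Gamma(B^f).
\end{equation}
A \emph{random extension} of a subspace $D$ is obtained by adjoining independent uniformly random vectors. In a \emph{random exchange}, $N$ is the image of a uniformly random linear map on $\F_{q^k}$. Each block on the right of \eqref{eq:exchange} is then a random extension of $\ker f$, which lies in an edge of $B$.

\subsection{Anchored spaces}
Fix a space $S$ of dimension $s\equiv n\pmod h$ with $2k\le s<2k+h$. We consider spaces $V=V^\circ\oplus S$, where $V^\circ$ is an $L$-space, with projection $\pi\colon V\to V^\circ$. For an $L$-subspace $W\le V^\circ$, the \emph{core} $K(W)$ is the graph of all edges $Z$ for which $\pi(Z)$ spans $W$ over $L$. Since $\Gamma(W\oplus S)=\sum_{W'\le W}K(W')$, Lemma~\ref{lem:rcs} and M\"obius inversion give
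\begin{equation}\label{eq:core}
\lambda_0K(W)\in\Lambda(\Gamma(W\oplus S)).
\end{equation}

Let $h_1$ be a large constant depending on $k$. An \emph{anchor of rank $j$}, $0\le j\le t$, is an $L$-linear surjection
\[x=(x_1,\dots,x_j)\colon V^\circ\to F_1\times\dots\times F_j,\]
where the $F_i\subseteq\overline{\F}_q$ are finite fields containing $L$, such that $[F_i:\F_q]\ge h_1$ and $\dim\ker x\ge h_1$. We put $x(S)=0$, but $\ker x$ always means the kernel in $V^\circ$. Define
\[G=G(V,x)=\{Z: x_1|_Z,\dots,x_j|_Z\text{ are linearly independent over }\overline{\F}_q\}.\]
This graph is a union of cores, and for $j=0$ it is $\Gamma(V)$.

A number is \emph{small} if it is bounded in terms of $k$ without reference to $h_1$. An event is \emph{likely} if it fails with probability at most $q^{a-h_1}$ for a small $a$. An intersection of $q^a$ likely events is likely for small $a$. We take $h_1$ so large that it exceeds the small dimensions used below and that the likely events used below have probability above $3/4$.

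\begin{lemma}\label{lem:generic}
Let $Z$ be an edge, $N$ an $L$-space of small dimension, $f\in\Hom(Z,N)$, and let $\varphi\in\Hom_L(N,V^\circ)$ be uniformly random. Suppose that the extensions of $x$ and $f$ to $Z\otimes\overline{\F}_q$ have a common kernel of dimension at most $t-j$. Then it is likely that $Z^{\varphi f}\in G$.
\end{lemma}
\begin{proof}
It is likely that $\varphi$ is injective and that $\varphi(N)\cap Z=0$. In coordinates, $x\circ(1+\varphi f)=x+\Xi f$, where the matrix $\Xi$ has independent entries, uniform in $F_i$ in row $i$. By hypothesis, the rank of $f$ and the rank of $x$ on $\ker f$ add up to at least $j$. So $x+\Xi f$ has rank $j$ for some $\Xi$ over $\overline{\F}_q$. Apply the Schwartz--Zippel lemma to a suitable $j\times j$ minor.
\end{proof}

The hypothesis is automatic for $Z\in G$, and components in $S$ do not affect $x$. Hence, if $D$ lies in an edge of $G$, a random extension of $D$ to small dimension is likely to have all its edges in $G$.

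\section{Signed decompositions}\label{sec:signed}
The blocks in \eqref{eq:core} may contain edges outside $G$. We show that these can be avoided.

\begin{proposition}\label{prop:signed}
For every anchored space, $\lambda_0G\in\Lambda(G)$.
\end{proposition}
\begin{proof}
Let $K=K(W)\subseteq G$ be a nonempty core and $A=W\oplus S$, so that $\dim A\le a:=th+s$. Let $y\colon A\otimes L\to x(W)$ be the $L$-linear extension of $x$, and put $j'=\dim_Lx(W)$. For an $L$-subspace $H$ with $H\cap W=0$ put
\[K[H]=\sum_{\sigma\in\Hom_L(x(W),H)}K^{\sigma y}.\]
Let $N'\le\ker x$ be an $L$-subspace of small dimension with $N'\cap W=0$. There is an $L$-subspace $N$ of any prescribed small dimension, with $N\cap(W\oplus N')=0$, such that for all edges $Z\le A$ and all $f\in\Hom(A,N\oplus N')$ with $N$-component $f_N$,
\begin{equation}\label{eq:good}
\dim_L\bigl(\ker f_N\cap\ker y\cap(Z\otimes L)\bigr)\le t-j'\quad\Longrightarrow\quad Z^f\in G.
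\end{equation}
Indeed, over $\overline{\F}_q$ the kernel of $y$ has codimension $j'-j$ in the kernel of $x$, so Lemma~\ref{lem:generic} applies. In particular, $K^{\sigma y}$ is a core in $G$ for every $\sigma\in\Hom_L(x(W),N\oplus N')$.

We claim that $\lambda_0K[H]\in\Lambda(G)$ whenever $H\le N\oplus N'$ projects onto a subspace of $N$ of $L$-dimension at least $a$. Write $H=H_1\oplus(H\cap N')$ and apply Lemma~\ref{lem:code} over $L$ with values in $H_1$. Both $C$ and $C+f_0$ produce $K\up H_1$, so
\[K[H]=\sum_{\sigma\in\Hom_L(x(W),H\cap N')}\Bigl(\sum_{f\in C+f_0}K^{f+\sigma y}-\sum_{f\in C\setminus C_0}K^{f+\sigma y}\Bigr).\]
By \eqref{eq:good}, all edges of each of the spaces $A^{f+\sigma y}$ lie in $G$. The claim follows from \eqref{eq:core}.

First take $N'=0$ and $N=E^{t+1}$, where $[E:L]=a$. The image of any $\sigma$ spans a proper $E$-subspace of $N$. Hence $\sum_H\mu(H,N)K[H]=0$, where $H$ runs over the $E$-subspaces of $N$ and $\mu$ is the M\"obius function. Here $K[0]=K$ and $\mu(0,N)=\pm q^b$ with $b=ha\binom{t+1}2$. By the claim,
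\begin{equation}\label{eq:torsion}
q^b\lambda_0K\in\Lambda(G)\qquad\text{for every core }K\subseteq G.
\end{equation}

Now let $[E':L]=b$, and take $N=E'$ and $N'=(E')^t$. The number of $E'$-hyperplanes of $N\oplus N'$ that contain the image of a given $\sigma$ is $1$ modulo $|E'|$. So the sum of $K[H]$ over these hyperplanes differs from $K[N\oplus N']$ by $|E'|$ times a sum of cores in $G$. Every hyperplane other than $N'$ projects onto $N$. By the claim and \eqref{eq:torsion}, $\lambda_0K[N']\in\Lambda(G)$.

Finally, group the cores $K(W)$ of $G$ according to the pair $(x(W),W\cap\ker x)$, and choose one such $N'$ for each pair. The group $\Hom_L(x(W),N')$ acts freely on the cores with a given pair. So $G$ is a disjoint union of graphs $K[N']$.
\end{proof}

\section{Absorbers}\label{sec:absorber}
A block $Y$ is \emph{flat} if there are a linear injection $\iota\colon Y\to L$ and a map $g(u)=\sum_{i<t}u^{q^i}g_i$ with $g_i\in V^\circ$ such that $\pi|_Y=g\iota$.

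A \emph{container} is either $S$ or the image of a map $g+g_S\colon L\to V$, with $g\ne0$ as above and $g_S\in\Hom(L,S)$. Since $\dim\ker g<t$, a container has dimension at least $k$. The flat blocks are exactly the blocks in containers. Moore matrices are invertible, so all edges of a container lie in the core of $\langle g_0,\dots,g_{t-1}\rangle_L$. By interpolation, every edge lies in a container.

A block is \emph{tradable} if it belongs to a packing that covers the same edges as some packing of flat blocks, all these edges lying in $G$.

\begin{lemma}\label{lem:tradable}
If $D$ lies in an edge of $G$, then a random extension of $D$ to dimension $k$ is likely to be tradable.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:generic} we may assume $D\in G$. Let $v_1,\dots,v_{k-t}$ be the random vectors, and choose a flat block $Y=D\oplus\langle y_1,\dots,y_{k-t}\rangle$ with injection $\iota$. Let $\psi\colon L^{k-t}\to V$ be an $\F_q$-linear map that sends the $i$th unit vector to $v_i-y_i$ and for which $\pi\psi$ is $L$-linear. Then $\pi\psi$ is uniformly random. So it is likely that $\psi$ is injective, that its image $N$ meets $Y$ trivially, and that $\Gamma(Y)\up N\subseteq G$.

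Let $C$ consist of the maps $y\mapsto\psi\bigl(\sum_{i<t}\iota(y)^{q^i}u_i\bigr)$ with $u_i\in L^{k-t}$. Every coset of $C$ in $\Hom(Y,N)$ decomposes $\Gamma(Y)\up N$. The code $C$ itself gives flat blocks, and one coset gives the block $D+\langle v_1,\dots,v_{k-t}\rangle$.
\end{proof}

\begin{lemma}\label{lem:absorber}
Let $\dim V$ be bounded and $H\in\Lambda(G)$ with $0\le H\le\lambda_0G$. For a space $N'$ of bounded dimension there are a multiset $\cQ^+$ and a packing $\cQ^-$, both consisting of lifts of tradable blocks to $V\oplus N'$, such that
\[\partial\cQ^+=H+\partial\cQ^-\]
and no edge of $\partial\cQ^-$ lies in $V$.
\end{lemma}
\begin{proof}
Every edge of $G$ lies in a $(t+k)$-space whose edges are in $G$. Reduce the coefficients of a representation of $H$ modulo $\Delta$, and correct the result with Lemma~\ref{lem:decoder}. This writes $H$ as a signed sum of $q^{O(1)}$ terms $\Gamma(B)\subseteq G$. The positive and the negative \emph{load} of an edge count the terms of that sign which contain it.

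We modify the sum by $q^{O(1)}$ random exchanges in $V\oplus N'$, where this bound does not depend on $N'$. In an exchange at $B$ with space $N$, it is likely that the new blocks project onto tradable blocks, by Lemma~\ref{lem:tradable}. An edge of $B+N$ outside $B$ contains a uniformly random vector. So, except with probability $q^{O(1)-\dim N'}$, no such edge lies in $V$ or has been covered before. We always choose outcomes with these properties. An exchange then preserves the loads of old edges, and it gives each new edge load one of each sign.

First exchange every block once. Then let $Z\le V$ be an edge with nonzero negative load. It lies in a negative block $B^-$ and, as $H\ge0$, in a positive block $B^+$. After an exchange at $B^+$ we may assume $B^+\cap B^-=Z$. Now make exchanges at $B^+$ and $B^-$, both with $\ker f_0=Z$. Couple their spaces $N^\pm$ so that $(B^+)^{f_0}$ and $(B^-)^{f_0}$ are the same random extension $B^0$ of $Z$, and choose them independently otherwise. It is likely that
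\[(B^++N^+)\cap(B^-+N^-)=B^0 .\]
The two copies of $B^0$ cancel. Both loads of $Z$ drop by one, the other old loads are unchanged, and every new edge has load one of each sign. Repeat this until no edge in $V$ has a negative load. Let $\cQ^+$ and $\cQ^-$ be the terms of the two signs.
\end{proof}

\section{Exact decompositions of lifts}\label{sec:lifts}
In this section $m=\dim V$ is bounded. We show that $\lambda_0(G\up N)$ has a decomposition once $\dim N$ exceeds a bound. To this end we replace lifts by labels.

\subsection{Polynomial labels}
For each of $F=\F_{q^m}$ and $F=\F_{q^{m+1}}$, embed $V$ in $F$ and define
\[M\colon V\otimes F\to F^t,\qquad M(v\otimes c)=(cv^{q^l})_{0\le l<t}.\]
For an edge $Z$, the restriction of $M$ to $Z\otimes F$ is bijective. Let $b_Z$ be its inverse. For $f\in\Hom(Z,F)$, the map $fb_Z$ lists the coefficients of the linearized polynomial of $q$-degree less than $t$ that interpolates $f$.

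Let $e(Z)\in\F_q^d$ be the vector of all $\F_q$-coordinates of the two maps $b_Z$. For $e\in\F_q^d$ we denote by $b(e)$ the map belonging to the first field. A block $Y$ defines the affine subspace
\[\mathbb{A}_Y=\{e: b(e)\text{ has values in }Y\otimes F\text{ and }Mb(e)=\mathrm{id}\}.\]
It contains $e(Z)$ for all $Z\le Y$. If two blocks have no common edge, then their affine subspaces are disjoint, because $b(e)$ has rank $t$. All \emph{polynomials} in this section have bounded degree.

\begin{lemma}\label{lem:labels}
For bounded $\delta$ there are a space $N$ of bounded dimension and maps $\Phi_Z\colon\Hom(Z,N)\to\F_q$ with the following property. For every polynomial $p$ on $\F_q^d$ of degree at most $\delta$, some set $C(p)\subseteq\Hom(V,N)$ restricts bijectively onto $\Phi_Z^{-1}(p(e(Z)))$ for every edge $Z$. Moreover, $0\in C(0)$.
\end{lemma}
\begin{proof}
Call a vector space of functions on edges \emph{realizable} if it contains the constants and has the stated property for some $N$ and $\Phi_Z$.

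A coordinate $\phi$ of $e$ has the form $\phi(Z)=T(f_1b_Z)$ for a fixed $f_1\in\Hom(V,F)$ and an $\F_q$-linear functional $T$. Put $\Phi_Z(f)=T(fb_Z)$. Let $C(\alpha+\beta\phi)$ consist of the maps $\beta f_1+g$, where $g$ has $q$-degree less than $t$ and $T$ takes the value $\alpha$ on its coefficients. This realizes $\langle1,\phi\rangle$.

Let $\mathcal{F}_1,\mathcal{F}_2$ be realizable on $N_1,N_2$, and work on $N_1\oplus N_2$. Then $\mathcal{F}_1+\mathcal{F}_2$ is realized by
\[\Phi=\Phi_1+\Phi_2,\qquad C(p_1+p_2)=\bigcup_{r\in\F_q}C_1(p_1+r)\times C_2(p_2-r).\]
If $\mathcal{F}_2=\langle1,\phi\rangle$, then $\langle1\rangle+\phi\mathcal{F}_1$ is realized by
\[\Phi=\phi\,\Phi_1+\Phi_2,\qquad C(\alpha+\phi p_1)=\bigcup_{r\in\F_q}C_1(p_1+r)\times C_2(\alpha-r\phi).\]
A bounded number of these steps yields all polynomials of degree at most $\delta$.
\end{proof}

Let $\cL$ be an $\F_q$-space of bounded dimension. A \emph{labelled block} $(Y,p)$ consists of a block and a polynomial map $p\colon\F_q^d\to\cL$. It covers the pairs $(Z,p(e(Z)))$ with $Z\le Y$. Apply Lemma~\ref{lem:labels} in each coordinate of $\cL$, and replace $(Y,p)$ by the lifts $Y^f$ with $f\in C(p)$. This turns a decomposition of $\lambda_0(G\times\cL)$ into labelled blocks into a decomposition of $\lambda_0(G\up N)$. If the former contains $(Y,0)$, then the latter contains $Y$.

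\begin{lemma}\label{lem:frames}
(a) For bounded $u$, there is a polynomial map that takes the independent $r$-tuples in $\F_q^u$ bijectively to $\prod_{i<r}(\F_q^{u-i}\setminus0)\times\F_q^{r(r-1)/2}$. There are also polynomial maps $w_1,\dots,w_{u-r}$ that extend each such tuple to a basis.

(b) There are polynomial maps whose values at $e(Z)$ form a basis $z_1,\dots,z_t$ of $Z$ for every edge $Z$.
\end{lemma}
\begin{proof}
(a) For $i\in\{u,u+1\}$, the norm of $\F_{q^i}$ gives a form $\nu_i$ of degree $i$ on $\F_q^u$ without nontrivial zeros such that $\nu_i(a)\equiv a_1^i$ modulo $a_2,\dots,a_u$. Write $\nu_{u+1}-a_1\nu_u=\sum_{i\ge2}a_iP_i$ and put
\[\omega_a(v)=\nu_u(a)v_1+\sum_{i\ge2}P_i(a)v_i,\qquad P(a)v=\Bigl(\omega_a(v),\bigl(\nu_{u+1}(a)v_i-\omega_a(v)a_i\bigr)_{i\ge2}\Bigr).\]
For $a\ne0$ the matrix $P(a)$ is invertible and maps $a$ to a multiple of the first unit vector. Let $a$ be the first member of the tuple. Apply $P(a)$ to the other members, record their first coordinates, and use induction on the remaining coordinates. The $w_i$ are pulled back with the adjugate of $P(a)$.

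(b) We have $Z\otimes\F_{q^{m+1}}\cong(Z\otimes\F_{q^m})\oplus Z$ over $\F_q$. So the two maps $M$ and $b_Z$ give an isomorphism $\F_q^{mt}\oplus Z\to\F_q^{(m+1)t}$. The images of the unit vectors of $\F_q^{mt}$, and the $Z$-component of the inverse map, are polynomial in $e(Z)$. Extend these images to a basis by (a), and take the $Z$-components of the preimages of the $t$ new vectors.
\end{proof}

\subsection{Nonzero labels}
\begin{lemma}\label{lem:tile}
There are a field $E$ of bounded degree and bounded integers $r,a$ such that, for every core $K$, the set $K\times(E^*)^r\times\F_q^a$ decomposes into labelled blocks. Every flat block with edges in $K$ occurs, with some label, in this decomposition.
\end{lemma}
\begin{proof}
Let $E$ have degree $(h+s)!$. A factor $\F_q^i\setminus0=\F_{q^i}^*$ of a label set, with $i\le h+s$, can be turned into $E^*$ by multiplying the labels with coset representatives. Missing factors can be added by using all constant labels.

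We first decompose into labelled containers. For $K=K(0)$ we take $S$ itself. Let $K=K(W)$ with $W\ne0$, and consider all $\gamma=g+g_S$ for which the coefficients of $g$ span $W$. Let $Z\in K$ have the basis $z_i$ of Lemma~\ref{lem:frames}. Given independent $a_1,\dots,a_t\in L$, the equations $\gamma(a_i)=z_i$ determine $g$, and they determine $g_S$ up to its values on the vectors $w_i(a_1,\dots,a_t)$. For fixed $\gamma$, the solutions are $a_i=\gamma'(z_i)+c_i$, where $\gamma'$ is a fixed linear section and $c_i\in\ker\gamma$.

For each $\gamma$ and each $(c_i)$, give the container $\gamma(L)$ the polynomial label $\bigl((a_i),(g_S(w_i))\bigr)$. These labelled containers cover
\[K\times\{\text{independent }t\text{-tuples in }L\}\times S^{h-t}\]
exactly once. Lemma~\ref{lem:frames}(a) brings the label set into the required form.

Next let $A$ be a space of dimension $u>k$. For an edge $Z\le A$, let $w_1,\dots,w_{u-t}$ be a polynomial complement of $z_1,\dots,z_t$ in $A$. For each nonzero functional $\chi$ on $A$, give $\ker\chi$ the label $(\chi(w_i))_i$. These labelled hyperplanes cover $\Gamma(A)\times(\F_q^{u-t}\setminus0)$ exactly once. Apply this step repeatedly to each container, appending the new labels, until the dimension is $k$. Every block of the container then occurs.
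\end{proof}

\subsection{The remaining labels}
\begin{proposition}\label{prop:labels}
There is a label space $\cL$ of bounded dimension with the following property. For every multiset $\cQ$ of blocks with $\partial\cQ\le\lambda_0G$, some decomposition of $\lambda_0(G\times\cL)$ into labelled blocks contains the $(Y,0)$, $Y\in\cQ$.
\end{proposition}
\begin{proof}
Let $\cL=U^r\times\F_q^a$, where $U$ is an $E$-space whose bounded dimension is chosen last. No $O(1)$ in this proof depends on it. The set $G\times(U\setminus0)^r\times\F_q^a$ is partitioned into \emph{tiles}
\[K\times E^*u_1\times\dots\times E^*u_r\times\F_q^a,\]
where $K$ is a core. By Lemma~\ref{lem:tile}, each tile can be decomposed $\lambda_0$ times. Let $\delta$ bound the degrees in that lemma.

There remain at most $q^{O(1)}|U|^{r-1}$ labels $\ell$. For each of them we have to cover $H\times\{\ell\}$, where $H=\lambda_0G$ if $\ell\ne0$, and $H=\lambda_0G-\partial\cQ$ if $\ell=0$. By Proposition~\ref{prop:signed}, $H\in\Lambda(G)$.

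\emph{Step 1: a labelled absorber.} Take $\cQ^\pm$ from Lemma~\ref{lem:absorber}. Give the lifted edge $Z^f$ the label $fb_Z$. A lifted block $Y^f$, with $f$ extended to $V$, then becomes the labelled block $(Y,fb(e))$.

For each $B=Y^f\in\cQ^-$ choose an affine map $\theta_B$ on $\F_q^d$ with zero set $\mathbb{A}_Y$. Choose these maps so that their images span pairwise trivially intersecting subspaces of one space. Since $|\cQ^-|\le q^{O(1)}$, a space of bounded dimension suffices. Put $p_B=(fb(e),\theta_B)$, and let $\cL_0$ be the resulting label space.

As $Y$ is tradable, it lies in a packing that covers the same edges as a packing $\mathcal{T}_B$ of flat blocks. Let $\cR$ consist of all $(Y',p_B)$ with $B\in\cQ^-$ and $Y'\in\mathcal{T}_B$. Then $|\cR|\le q^{O(1)}$, and $H\times\{0\}+\partial\cR$ decomposes into labelled blocks.

For $\beta=(Y',p)\in\cR$ put $\Pi_\beta=\{(e,p(e)):e\in\mathbb{A}_{Y'}\}$. These affine subspaces are pairwise disjoint. For the same $B$, this holds because $\mathcal{T}_B$ is a packing. For $B_1=Y_1^{f_1}\ne B_2=Y_2^{f_2}$, a common point has $\theta_{B_1}(e)=\theta_{B_2}(e)=0$ and $(f_1-f_2)b(e)=0$, so $B_1$ and $B_2$ would share an edge. In the same way, $\Pi_\beta$ is disjoint from $\F_q^d\times\{0\}$, because no edge of $\partial\cQ^-$ lies in $V$.

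\emph{Step 2: linearization.} Let $\Psi$ be the $E$-space of $E$-valued polynomials on $\F_q^d\times\cL_0$ of degree at most $\delta+2$ that vanish on $\F_q^d\times\{0\}$. Write $\ev(e,\xi)\in\Psi^*$ for evaluation at $(e,\xi)$. For $\beta=(Y,p)\in\cR$, let $U_\beta$ be the $E$-span of the vectors $\ev_Z=\ev\bigl(e(Z),p(e(Z))\bigr)$ with $Z\le Y$.

Let $\eta$ be a polynomial in $e$ of degree at most $\delta$. Disjoint affine subspaces are separated by an affine function. Multiplying $\eta$ by at most two such functions, we find a member of $\Psi$ that equals $\eta$ on $\Pi_\beta$ and vanishes on any one given $\Pi_{\beta'}$ with $\beta'\ne\beta$. Hence $\eta$ defines a functional on $U_\beta$ with $\eta(\ev_Z)=\eta(e(Z))$. Moreover, a vector $w\in U_\beta$ with $\eta(w)\ne0$ lies in no other $U_{\beta'}$.

\emph{Step 3: embedding.} We treat the labels $\ell=(\ell_1,\dots,\ell_r,\alpha)$ one at a time. Choose independent uniformly random $\varphi_i\in\Hom_E(\Psi^*,U)$, and substitute labels by
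\[(e,\xi)\longmapsto\bigl((\ell_i+\varphi_i(\ev(e,\xi)))_i,\alpha\bigr).\]
This sends the label $0$ to $\ell$. So $H\times\{\ell\}$ together with the image of $\partial\cR$ decomposes. It remains to make the images of all $\beta\in\cR$ part of the decomposition of the tiles.

Let $\beta=(Y,p)$, and let $(Y,(\eta_1,\dots,\eta_r,\eta_0))$ be a labelled block from Lemma~\ref{lem:tile}. On $U_\beta$ put $\varphi_i^\beta(w)=\varphi_i(w)+\mathbf{1}(w)\ell_i$, where $\mathbf{1}$ is the functional of the constant polynomial $1$. Consider the two families of labelled blocks over $Y$ with the labels
\begin{align}
&\bigl((\varphi_i^\beta(\ev_Z+c_i))_i,\alpha\bigr),&&c_i\in U_\beta,\ \eta_i(c_i)=0,\label{eq:new}\\
&\bigl((\eta_i(e(Z))\,\varphi_i^\beta(w_i))_i,\alpha\bigr),&&w_i\in U_\beta,\ \eta_i(w_i)=1.\label{eq:old}
\end{align}
They cover the same pairs, since $\eta_i(e(Z))\ne0$ for $Z\le Y$ and $1\le i\le r$. The family \eqref{eq:new} contains the image of $\beta$. Each member of \eqref{eq:old} belongs to a decomposition of the tile with $u_i=\varphi_i^\beta(w_i)$. To see this, scale the labels of Lemma~\ref{lem:tile} by the $u_i$ and add $\alpha-\eta_0$ to the last component.

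So it suffices that all these $u_i$ are nonzero and that all these tiles are distinct and unused. For each of the $q^{O(1)}$ choices of $(\beta,w)$, the tuple $(u_i)$ is uniform in $U^r$. For two different choices, some $w_i$ and $w_i'$ are linearly independent over $E$, by Step~2, so $u_i$ and $u_i'$ are independent. At most $q^{O(1)}|U|^{r-1}$ tiles have been used before. The probability of failure is thus at most $q^{O(1)}/|U|$, which is less than one for a suitable bounded $\dim U$.
\end{proof}

\subsection{Flexible decompositions}
To obtain simple designs we keep alternatives in store. Put $R=q^{3k^3}$. A \emph{flexible decomposition} is a representation as a sum of graphs, called \emph{parts}, with $q^{O(1)}$ edges each. Every part comes with $R$ decompositions into blocks, and no block occurs twice in the whole collection.

\begin{lemma}\label{lem:flex}
There is an $L$-space $N_2$ of bounded dimension with the following property. Let $\cQ\subseteq\mathcal{B}$ be multisets of blocks in a space $A$, with multiplicities at most $\lambda_0$. Then $\sum_{Y\in\mathcal{B}}\Gamma(Y)\up N_2-\partial\cQ$ has a flexible decomposition with no block in $A$.
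\end{lemma}
\begin{proof}
Let $N_2$ have at least $\lambda_0R$ one-dimensional $L$-subspaces $Lu$. For a block $Y$, let $C_1\le\Hom(Y,L)$ be the Gabidulin code, $f_0\in\Hom(Y,L)\setminus C_1$, and $C=C_1\otimes_LN_2$. Then $C+f_0u$ decomposes $\Gamma(Y)\up N_2$, and
\[(C_1u\setminus0)\cup\bigl((C\setminus C_1u)+f_0u\bigr)\]
decomposes $\Gamma(Y)\up N_2-\Gamma(Y)$. These sets do not contain $0$, and they are disjoint for different $Lu$. Give $R$ of the subspaces $Lu$ to each copy of $Y$.
\end{proof}

\begin{proposition}\label{prop:lift}
There is a bounded $\nu$ with the following property. If $\dim N\ge\nu$ is bounded and $\partial\cQ\le\lambda_0G$, then $\lambda_0(G\up N)-\partial\cQ$ has a flexible decomposition with no block in $V$.
\end{proposition}
\begin{proof}
Write $N=N_1\oplus N_3\oplus N_2$ with $\dim N_3\ge k$. By Proposition~\ref{prop:labels} and Lemma~\ref{lem:labels}, $\lambda_0(G\up N_1)$ has a decomposition containing $\cQ$, for a suitable $N_1$. Lift its blocks by Gabidulin codes with values in $N_3$, and apply Lemma~\ref{lem:flex}.
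\end{proof}

\section{Designs of the smallest index}\label{sec:smallest}
Let $V=V'\oplus U$, where $x$ restricts to an anchor on $V'$ and $U\le\ker x$. Suppose that the $L$-structure of $U$ extends to a field $F$ of degree at least $h_1$ that contains all $F_i$. For $Z\in G$, the vectors $(x(z),z_U)$, $z\in Z$, span an $F$-subspace of $F^j\oplus U$ that projects onto $F^j$. This subspace has the form
\[\{(\xi,\tau\xi+u):\xi\in F^j,\ u\in U'\}\]
for a unique $U'\le U$ of $F$-dimension $\rho\le t-j$ and a unique $\tau\in\Hom_F(F^j,U/U')$. The edges with given $(U',\tau)$ form a \emph{cell}.

Lift $\tau$ to $U$ and let $x'\colon U'\to F^\rho$ be coordinates. The cell is the image of $G(V'\oplus U',(x,x'))$ under the shear $v\mapsto v+\tau x(v)$. So the cells partition $G$ into graphs of the same kind as $G$, with anchors of rank $j+\rho$.

\begin{proposition}\label{prop:induction}
Let $(V,x)$ be anchored with $[F_i:\F_q]\le c$, and let $\dim V$ be sufficiently large in terms of $k$ and $c$. Let $\cQ$ be a multiset of blocks with $\partial\cQ\le\lambda_0G$ that lies in a subspace $V_0$ of dimension at most $c$. Then $\lambda_0G-\partial\cQ$ has a flexible decomposition with no block in $V_0$.
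\end{proposition}
\begin{proof}
We regard $c$ as bounded and use downward induction on the rank $j$, for all $c$ at once. Choose a field $F$ of bounded degree, at least $h_1$, that contains $L$ and all $F_i$. We write
\[V=V_1\oplus U_2,\qquad V_1=V'\oplus U_1,\qquad U_1\oplus U_2\le\ker x,\]
where $U_1$ is an $F$-space and $U_2$ is a space over an extension $F'$ of $F$. The choices are made in the following order.
\begin{enumerate}
\item $V'\ge V_0$ is anchored by $x$. It has bounded dimension, and its codimension is divisible by $[F:\F_q]$.
\item Call the cells of $G(V_1,x)$ with respect to $U_1$ \emph{pieces}. A piece $K$ is the graph of an anchored space $V_K$ of dimension at most $\dim V'+t[F:\F_q]$. Let $[F':F]$ be bounded, and at least this number and the $\nu$ of Proposition~\ref{prop:lift} for such spaces.
\item $\dim V_1$ is bounded, but large enough for the uses of Lemma~\ref{lem:absorber} and of the induction hypothesis below. Its residue is chosen so that $U_2$ is an $F'$-space.
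\item $\dim V$ is so large that each piece $K$ can be given its own one-dimensional $F'$-subspace $N_K\le U_2$.
\end{enumerate}
Note that $\cQ$ lies in the piece $K_0=G(V',x)$. From now on, \emph{cell} refers to $G$ and $U_2$.

\emph{Cells with $\rho=0$.} For each piece $K$ and each $\tau\in\Hom_{F'}((F')^j,U_2/N_K)$, let $T(K,\tau)$ be the image of $K\up N_K$ under the shear by $\tau$. Apply Lemma~\ref{lem:code} over $F$, with $A=V_K$, $y=x$, and $N=N_K$. It gives
\[K\up N_K=\sum_{f\in C_0}K^f+X,\qquad X=\sum_{f\in C\setminus C_0}K^f.\]
As $K$ and $\tau$ vary, the sheared graphs $K^f$ with $f\in C_0$ partition the union of the cells with $\rho=0$. The sheared graph $X$ lies in the cell $(N_K,\tau)$, and this cell determines $K$ and $\tau$. So the graphs $T(K,\tau)$ are pairwise disjoint.

By Proposition~\ref{prop:lift}, each $\lambda_0T(K,\tau)$ has a flexible decomposition with no block in $V_1$. For $(K,\tau)=(K_0,0)$ we first remove $\partial\cQ$. If $j=t$, then $X$ is empty, there are no other cells, and we are done.

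\emph{Cells with $\rho\ge1$.} Their anchors have rank greater than $j$ and fields of bounded degree, and none of their edges lies in $V_1$. The induction hypothesis handles every such cell that has not been touched.

It remains to treat $\lambda_0(G'-X)$ where, after undoing the shear, $G'=G(V_1\oplus N_K,(x,x'))$. Proposition~\ref{prop:signed} gives $\lambda_0K\in\Lambda(K)$. Lifting this representation by each $f\in C\setminus C_0$ gives $\lambda_0X\in\Lambda(X)$. Apply Lemma~\ref{lem:absorber} to $H=\lambda_0X$ in the anchored space $V_K\oplus N_K$, whose dimension is bounded independently of $V_1$. Place the spaces $N'$ and $N_2$ in $V_1\cap\ker x$ so that the sum
\[V_0'=V_K\oplus N_K\oplus N'\oplus N_2\]
is direct. Put $P=(\partial\cQ^-)\up N_2$. Let $\cQ'$ consist of $\cQ^+$ and of the lifts of the blocks of $\cQ^-$ by the nonzero words of a Gabidulin code with values in $N_2$. Then $\partial\cQ'=\lambda_0X+P\le\lambda_0G'$, and therefore
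\[\lambda_0(G'-X)=(\lambda_0G'-\partial\cQ')+P.\]
By induction, the first summand has a flexible decomposition with no block in $V_0'$. By Lemma~\ref{lem:flex}, $P$ has one, and all its blocks lie in $V_0'$. So their union is flexible. None of these blocks contains an edge of $X$, so none of them was used for $T(K,\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
Here $\lambda_0=1$. Write $\F_q^n=V^\circ\oplus S$ and apply Proposition~\ref{prop:induction} with $j=0$. Choose one decomposition of each part and add $\cQ$. The formula follows from the packing bound.
\end{proof}

\section{Designs of arbitrary index}\label{sec:other}
We now prove Theorem~\ref{thm:main}. Let $V=\F_q^n$ with $n$ large, $\lambda_{\max}=\gauss{n-t}{k-t}$, and $\kappa=\gauss kt$. By taking complements we may assume $\lambda\le\lambda_{\max}/2$.

The \emph{degree} of a multiset of blocks is the largest number of its members through an edge. If $\mathcal{F}$ has degree at most $\gamma$ and $\dim D=i<k$, then at most $\gamma q^{\max(t-i,0)n}$ members of $\mathcal{F}$ contain $D$. Hence
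\begin{equation}\label{eq:avoid}
\Pr(\text{a random block through }D\text{ lies in }\mathcal{F})\le\gamma q^{-n+O(1)}.
\end{equation}

\subsection{Indices up to $q^{n/2}$}
By Proposition~\ref{prop:induction}, $\lambda_0\Gamma(V)$ has a flexible decomposition. Let $\mathcal{F}$ be a simple design of index $\lambda-\lambda_0$, possibly empty, and let $g\in\operatorname{GL}(V)$ be uniformly random.

Suppose that, for some part, each of the $R$ decompositions has a block $B$ with $gB\in\mathcal{F}$. A space of dimension $2tk$ contains fewer than $R$ blocks. So $2t+1$ of these blocks can be listed in such a way that none lies in the span of its predecessors.

There are $q^{tn+O(1)}$ such lists in all parts together. Fix one and expose $g$ on its blocks in order. By \eqref{eq:avoid}, all of them are mapped into $\mathcal{F}$ with probability at most $q^{-(2t+1)n/2+O(1)}$. So, for some $g$, every part has a decomposition whose image avoids $\mathcal{F}$. Adding these images to $\mathcal{F}$ gives a simple design of index $\lambda$.

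\subsection{Indices above $q^{n/2}$}
Put $\Lambda=\Lambda(\Gamma(V))$. We reserve a sparse set of blocks that can correct every $J\in\Lambda$ with $\|J\|_\infty\le\kappa$, and then round a fractional design.

The degree bounds below follow from the Chernoff bound, in its version for sums with bounded conditional expectations. In each case the increments are at most $q^{O(1)}$ and the asserted bound exceeds $q^{n/20}$, which allows a union bound over all edges.

\emph{Generators.} Let $v$ be the number of edges. By Lemma~\ref{lem:decoder}, $\Delta\mathbb{Z}^v\le\Lambda$, and chains of subgroups of $\Lambda/\Delta\mathbb{Z}^v$ have length at most $v\log_2\Delta$. Sample $\lceil q^{n/20}\rceil v$ independent random blocks. The probability that the next block enlarges their span in this quotient does not increase with time, so at the end it is at most $q^{-n/20+O(1)}$. By symmetry, the same bound holds for each fixed block.

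Thus $21k$ independent samples together give a generating set of degree at most $q^{n/20+O(1)}$. Also choose a random $(t+k)$-space through each edge. The blocks of these spaces form a multiset of degree at most $q^{n/20+O(1)}$.

Every $J$ as above is a combination of generators with coefficients in $[0,\Delta)$, plus $\Delta J'$ with $\|J'\|_\infty\le q^{n/20+O(1)}$. Express $\Delta J'$ by Lemma~\ref{lem:decoder} in the chosen spaces. It follows that there is a multiset $\mathcal{G}$ of signed blocks, of degree at most $q^{n/10+O(1)}$, such that every such $J$ is the signed sum over a submultiset.

\emph{Switches.} Choose a random exchange \eqref{eq:exchange} at each member $B$ of $\mathcal{G}$ in turn, conditioned on not repeating a block of an earlier exchange. As long as the degree of the earlier blocks is at most $q^{n/5}$, this condition holds with probability above $1/2$, by \eqref{eq:avoid}.

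An edge $Z$ with $\dim(Z\cap B)=i$ is covered with probability at most $q^{-(t-i)n+O(1)}$. For given $Z$ and $i$ there are at most $q^{n/10+(t-i)n+O(1)}$ such $B$. So the process succeeds and yields a set $\cR$ of distinct blocks of degree at most $q^{n/5}$.

Let $\mathcal{N}\subseteq\cR$ contain one side of each exchange, chosen so that passing to the other side adds the signed term $\pm\Gamma(B)$. Then, for every $J$ as above, $\partial\mathcal{N}+J$ is decomposed by a subset of $\cR$.

\emph{Rounding.} Give every block outside $\cR$ the weight $w=\lambda/\lambda_{\max}\le1/2$. The weighted cover differs from $\lambda\Gamma(V)-\partial\mathcal{N}$ by at most $q^{n/5}$ at each edge.

By \eqref{eq:avoid}, at least half of the $(t+k)$-spaces through an edge contain no block of $\cR$. Correct the error at that edge with Lemma~\ref{lem:decoder}, averaged over these spaces. For a fixed block, the probabilities of lying in a random $(t+k)$-space through $Z$ sum to $q^{O(1)}/\lambda_{\max}$ over all $Z$. So each weight changes by at most $q^{n/5+O(1)}/\lambda_{\max}<w$. We obtain weights in $[0,1]$ that vanish on $\cR$ and cover $\lambda\Gamma(V)-\partial\mathcal{N}$ exactly.

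The theorem of Beck and Fiala \cite{BF} states that, for a $0/1$ matrix with at most $\kappa$ ones in each column, a vector with entries in $[0,1]$ can be rounded to a $0/1$ vector so that every row sum changes by at most $\kappa$. Applied to the blocks outside $\cR$, it gives a set $\mathcal{B}$ such that
\[J=\lambda\Gamma(V)-\partial\mathcal{N}-\partial\mathcal{B}\]
satisfies $\|J\|_\infty\le\kappa$. By Lemma~\ref{lem:rcs}, $J\in\Lambda$. So $\mathcal{B}$ and a subset of $\cR$ form a simple design of index $\lambda$. This proves Theorem~\ref{thm:main}.\qed

\section{Conclusions}\label{sec:conclusions}
For given $t$ and $k$, the existence problem for simple subspace designs is now reduced to finitely many dimensions, and these are the same for all fields and all indices.

Our threshold is effective but enormous, because the label spaces of one step of the induction determine the dimensions of the next. It would be interesting to know whether $n_0$ can be linear in $k$ for fixed $t$. We also leave open whether the threshold for large sets of $q$-Steiner systems is independent of $q$. The method needs many spare dimensions, and it says nothing about small cases such as the $q$-analog of the Fano plane.

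\appendix
\section{Periodicity of the smallest index}\label{app:period}
We show that, for fixed $q$ and $n\ge k$, the number $\lambda_0(q,n)$ depends only on $n$ modulo $h$. It is coprime to $q$. Let $\ell\nmid q$ be a prime with valuation $v_\ell$, and put $v(m)=v_\ell(q^m-1)$. Then
\[v_\ell(\lambda_0)=\max_{0\le r\le t}\sigma_r,\qquad\sigma_r=\sum_{i=1}^r\bigl(v(k-t+i)-v(n-t+i)\bigr).\]
Let $d$ be the order of $q$ modulo $\ell$, or modulo $4$ if $\ell=2$. By lifting the exponent, there are $\alpha\ge0$ and $\beta>0$ such that $v(m)=\alpha$ for $d\nmid m$, and $v(m)=\alpha+\beta+v_\ell(m/d)$ for $d\mid m$. If $d>k$, then the maximum is $0$ for all $n$.

Let $d\le k$, so that $d\mid h$. Changing $n$ by a multiple of $h$ can alter $v(n-t+i)$ only if $d\mid n-t+i$ and $v_\ell(n-t+i)\ge v_\ell(h)$. This property of $i$ is preserved by the change. If no $i\le t$ has it, we are done. Otherwise let $i_0$ be the least one.

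Let $r\ge i_0$, and let $a$ and $b$ count the multiples of $d$ among the first $r$ numbers $k-t+i$ and $n-t+i$, respectively. Since $v_\ell(h/d)\ge v_\ell(\lfloor k/d\rfloor!)$, we have $\sigma_r\le\beta(a-b)$. If $a\le b$, then $\sigma_r\le\sigma_0$. Otherwise $a=b+1$, and the first multiple of $d$ in the first sequence occurs at a position $r'$ before the first one in the second sequence. Then $r'<i_0$ and $\sigma_{r'}\ge\beta\ge\sigma_r$. So the maximum is attained at a position below $i_0$, where the sums do not change.

\end{document}
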